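\documentclass[a4paper,12pt,intlimits,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\begin{document}
\title[A maximum principle for the BO equation]{A maximum principle for the Benjamin-Ono equation with small dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53 primary, 37K15, 35B50, 47B35 secondary}

\begin{abstract}
We prove that the solutions of the Benjamin-Ono equation, on the torus and on the line, are bounded uniformly in time and in the dispersion parameter $\e$. If the initial datum is in $H^s$, $s>1/2$, and has values in $[a,b]$, then the solution has values in $[a-o(1),\,a+4(b-a)+o(1)]$ as $\e\to0$. The factor $4$ is optimal. For analytic data of any size, the solution remains for all times bounded and analytic in a strip of width proportional to $\e$.
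\end{abstract}

\keywords{Benjamin--Ono equation, zero dispersion limit, Lax operator, finite gap potentials, radius of analyticity}
\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with real valued solutions of the Benjamin-Ono equation with dispersion parameter $\e>0$,
\begin{equation}\label{BO}
\partial_tu=\partial_x\big(\e|D|u-u^2\big),\qquad u(0)=u_0,\qquad D=-i\partial_x ,
\end{equation}
where $x$ varies in $X=\T:=\R/2\pi\Z$ or in $X=\R$. For any $s\ge0$, the problem is globally well-posed in $H^s_r(X):=H^s(X,\R)$ (cf. \cite{Mol}, \cite{IK}). We denote its solution by $u^\e$. For $\e=0$, smooth solutions preserve their range until a shock forms. For small $\e>0$, the shock is replaced by rapid oscillations which leave this range. Our goal is to bound these oscillations for all times, independently of $\e$. To state the results, let
$$
a:=\inf_X u_0,\qquad b:=\sup_X u_0 .
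$$

\begin{theorem}\label{thm1}
(i) Let $1/2<s\le1$ and $\sigma:=s-1/2$. There is a constant $C_s$ so that for any $u_0\in H^s_r(X)$, $\e>0$, $t\in\R$, and $x\in X$,
\begin{equation}\label{max}
a-C_sE\ \le\ u^\e(t,x)\ \le\ a+4(b-a)+C_sE ,
\end{equation}
where, with $A:=\||D|^su_0\|_{L^2(X)}$,
$$
E:=\e+\big(\e^\sigma A\big)^{\frac1{1+\sigma}}+\big(\e^\sigma A\,(b-a)\big)^{\frac1{2+\sigma}} .
$$
If $X=\R$, the first term of $E$ can be omitted.\\
(ii) For any Schwartz function $u_0\ge0$ on $\R$,
$$
\lim_{\e\to0}\ \sup_{t,x\in\R}u^\e(t,x)=4\max u_0 .
$$
\end{theorem}

\begin{remark}
(i) By item (ii), the factor $4$ in \eqref{max} cannot be lowered on the line. Neither can it be lowered on the torus, since we deduce the estimate on the line from the periodic one. The condition $s>1/2$ is needed for all elements of $H^s_r(X)$ to be bounded.\\
(ii) For $u_0\in H^1_r(X)$ one has $E=O(\e^{1/5})$. We do not claim that this rate is optimal, nor that the upper bound is attained for every datum.
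\end{remark}

Our second result says that no oscillations of wavelength shorter than $\e$ ever appear. For $|z|<1$, write $P_z(x):=(1-|z|^2)/|e^{ix}-z|^2$.

\begin{theorem}\label{thm2}
(i) Let $u_0\in C^\infty(\T,\R)$ have mean $m$, let $\delta>0$, and set $N:=\lceil(m-a+\delta)/\e\rceil$. For any sufficiently small $\e$ and any $t\in\R$, there are points $z_1,\dots,z_N$ with $|z_j|\le1-c\e$ so that for any $l,p\ge0$,
$$
\Big\|u^\e(t)-m+\e N-\e\sum_{j=1}^NP_{z_j}\Big\|_{C^l}\le C_{l,p}\,\e^p,
\qquad \|\partial_x^lu^\e(t)\|_{L^\infty}\le C_l\,\e^{-l}.
$$
The constants $c>0$, $C_{l,p}$, and $C_l$ do not depend on $t$ or $\e$.\\
(ii) There are absolute constants $c,C>0$ with the following property. Let $u_0\in L^2(X,\R)$ and $0<r\le1$, and assume that
$$
K_0:=r^{-1}+r^{-1/2}\|e^{2r|D|}u_0\|_{L^2(X)}<\infty .
$$
Then for any $0<\e\le1$ and $t\in\R$, $u^\e(t)$ extends holomorphically to the strip $|\Im x|<c\e/K_0$ and is bounded there by $CK_0$.
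\end{theorem}

The case $\e=1$ of item (ii) is of interest in itself.

\begin{corollary}\label{cor1}
Let $\e=1$, $u_0\in L^2(X,\R)$, and assume that $e^{r|D|}u_0\in L^2(X)$ for some $r>0$. Then the radius of spatial analyticity of the solution has a positive lower bound which is independent of $t\in\R$.
\end{corollary}

\noindent{\em Ausgangslage.}
The {\em weak} limit of $u^\e$ was identified by Miller and Xu \cite{MX} (line) and Gassot \cite{Ga} (torus) for suitable approximations of bell shaped data. G\'erard \cite{G} (line) and M\ae hlen \cite{Mae} (torus) identified it for general bounded data and showed that it has values in $[a,b]$. Weak convergence does not control the height of the oscillations. Pointwise asymptotics were obtained for rational data on the line by Blackstone, Gassot, G\'erard, and Miller \cite{BGGM}, and near the caustics by Blackstone, Miller, and Mitchell \cite{BMM}. They concern bounded times. The factor $4$ is predicted by formal modulation theory, as the ratio of the height of the leading wave of a dispersive shock to the size of the jump (cf. \cite{JMS}, \cite{Mat}). To our knowledge, no bound of $\|u^\e(t)\|_{L^\infty}$ independent of $\e$ was known for general smooth data beyond the breaking time, even on a bounded time interval. The classical conservation laws, combined with the Sobolev embedding, lose a power of $\e$.

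The closest result to Corollary \ref{cor1} that we know of is due to Wang \cite{W}, who proved global well-posedness in analytic Sobolev spaces for {\em small periodic} data. Corollary \ref{cor1} covers large data and the line, but its strip may be narrower than the initial one.

\smallskip
\noindent{\em Ideas of the proofs.}
We build on an idea of G\'erard, Kappeler, and Topalov \cite{GKT2}. For a finite gap potential $u$, the eigenfunctions of the Lax operator $L_u$ of large index $n$ are exactly
$$
\psi_n:=g_\infty e^{inx},\qquad g_\infty:=e^{i\partial_x^{-1}u},
$$
where $g_\infty$ is the gauge factor of Tao \cite{T}. In \cite{GKT2}, this fact and the density of finite gap potentials are used to study the gap lengths of arbitrary potentials by perturbation theory. In our problem the potential has size $1/\e$, and we need to reach indices $n$ of the same size. We therefore use the $\psi_n$ as trial functions in a trace inequality of Berezin type \cite{Be}. The outcome is a two-sided comparison, valid for all $n\ge0$, between the spectrum above $n$ and the negative frequency part of $\psi_n$ (Proposition \ref{prop1}). At $t=0$ this part is small once $n$ exceeds $-a/\e$. As the spectrum is conserved, it stays small for all times.

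Thus $\psi_n$ is always close to an inner function, and the derivative of its phase is the potential plus $n$. We bound this derivative by means of a difference quotient of $\psi_n$. For an inner function, the quotient is a boundary reproducing kernel of the model space (cf. \cite{AC}). The lower bound follows from the pointwise identity for $|D|$ used in \cite{CC}. The upper bound follows from Douglas' formula for the $\dot H^{1/2}$ norm and the conservation of the lowest eigenvalue (Proposition \ref{prop2}). All estimates are compatible with scaling, so they pass to the line.

\smallskip
\noindent{\em Organisation.}
Section \ref{sec2} and Section \ref{sec3} contain the two propositions just mentioned. The periodic cases of Theorem \ref{thm1} and Theorem \ref{thm2} are treated in Section \ref{sec4} and Section \ref{sec5}, and the line in Section \ref{sec6}. Appendix \ref{app} deals with the limit of large periods.

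\smallskip
\noindent{\em Notation.}
On $\T$ we use the inner product $\langle f|h\rangle=\frac1{2\pi}\int_0^{2\pi}f\bar h\,dx$, its norm $\|\cdot\|$, the Fourier coefficients $\widehat f(k)=\langle f|e^{ikx}\rangle$, and the Sobolev norms $\|\cdot\|_s$. The elements of $H^s_r(\T)$ of mean zero form the space $H^s_{r,0}$, and $\partial_x^{-1}$ is the primitive of mean zero. The Hardy space $H_+$ consists of the $f\in L^2(\T)$ with $\widehat f(k)=0$ for $k<0$, and $\Pi$ is the orthogonal projector onto it. We write $\mu_+:=\max\{\mu,0\}$. Constants denoted by $C$ may change from line to line.

\section{The spectrum of $L_u$ and the gauge factor}\label{sec2}

For $u\in H^0_{r,0}$, the Lax operator $L_uf=Df-\Pi(uf)$ is self-adjoint on $H_+$ with domain $H^1\cap H_+$. It has simple eigenvalues $\lambda_0<\lambda_1<\cdots$ and an orthonormal basis of eigenfunctions $f_n$. We use the following results of \cite{GK}, \cite{GKT1}, \cite{GKT2}.
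\begin{itemize}
\item[(L1)] The gap lengths $\gamma_k=\lambda_k-\lambda_{k-1}-1$ are nonnegative and $\lambda_n=n-\sum_{k>n}\gamma_k$. The map $u\mapsto(k\gamma_k(u))_{k\ge1}$ is continuous from $H^0_{r,0}$ to $\ell^1$.
\item[(L2)] The numbers $\lambda_n$ and $|\langle1|f_n\rangle|$, $n\ge0$, are conserved by \eqref{BO} with $\e=1$.
\item[(L3)] If $\gamma_k(u)=0$ for all $k>N$, then $u$ is smooth and for any $n\ge N$ one has $\lambda_n=n$ and, up to a phase, $f_n=\psi_n$. Such finite gap potentials are dense in $H^1_{r,0}$, because the Birkhoff map is a homeomorphism from $H^1_{r,0}$ onto a weighted $\ell^2$ space (\cite[Appendix A]{GKT1}).
\end{itemize}
By (L1) and since $D\ge0$ on $H_+$,
\begin{equation}\label{lambda0}
-\max u\le\lambda_0(u)\le0 .
\end{equation}

Since $Dg_\infty=ug_\infty$ and $|g_\infty|=1$, the functions $\psi_m$, $m\in\Z$, form an orthonormal basis of $L^2(\T)$ and satisfy $(D-u)\psi_m=m\psi_m$. Define
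\begin{equation}\label{ym}
c_k\equiv c_k(u):=\widehat{g_\infty}(-k),\qquad
y_m:=\psi_m-\Pi\psi_m=\sum_{j\ge1}c_{m+j}e^{-ijx},
\end{equation}
and for any integer $n\ge0$,
$$
\mathcal T_n(u):=\sum_{p\ge n}\big((p-n)-(\lambda_p-n)_+\big)=\sum_{p\ge n}\min\{p-n,\,p-\lambda_p\}.
$$
By (L1) the series converges, and $\mathcal T_n$ is continuous on $H^0_{r,0}$ because
$$
|\mathcal T_n(u)-\mathcal T_n(w)|\le\sum_{p\ge0}|\lambda_p(u)-\lambda_p(w)|\le\sum_{k\ge1}k\,|\gamma_k(u)-\gamma_k(w)| .
$$

\begin{proposition}\label{prop1}
For any $u\in H^1_{r,0}$ and any integer $n\ge0$,
$$
\sum_{k>n}\binom{k-n}{2}|c_k|^2\ \le\ \mathcal T_n(u)\ \le\ \sum_{k>n}(k-n)(2k-n+\max u)\,|c_k|^2 .
$$
\end{proposition}

\begin{proof}
The map $u\mapsto g_\infty$ is continuous from $H^1_{r,0}$ to $H^1$, so all three expressions are continuous on $H^1_{r,0}$. By (L3) we may assume that for some $N>n$, $\lambda_p=p$ and $f_p=\psi_p$ for all $p\ge N$. In particular, $y_m=0$ for $m\ge N$. Let $a_{pm}:=|\langle f_p|\psi_m\rangle|^2$ for $p\ge0$, $m\in\Z$. Then
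$$
\sum_{m\in\Z}a_{pm}=1,\qquad\sum_{p\ge0}a_{pm}=1-\|y_m\|^2,\qquad
\lambda_p=\langle(D-u)f_p|f_p\rangle=\sum_{m\in\Z}m\,a_{pm},
$$
and $a_{pm}=0$ if exactly one of $p$, $m$ is smaller than $N$. Since $\lambda_p\le p$,
\begin{equation}\label{TS}
\mathcal T_n=\sum_{m=n}^{N-1}(m-n)-S,\qquad S:=\sum_{p=0}^{N-1}(\lambda_p-n)_+ .
\end{equation}

To get the lower bound, let $J:=\{p<N:\lambda_p>n\}$. Then
$$
S=\sum_{p\in J}\sum_{m<N}(m-n)a_{pm}\le\sum_{m=n}^{N-1}(m-n)\big(1-\|y_m\|^2\big).
$$
As $\|y_m\|^2=\sum_{k>m}|c_k|^2$, it follows from \eqref{TS} that
$$
\mathcal T_n\ge\sum_{m\ge n}(m-n)\|y_m\|^2=\sum_{k>n}\binom{k-n}2|c_k|^2 .
$$

To get the upper bound, let $h_m:=\Pi\psi_m=\psi_m-y_m$. Expanding $h_m$ in the basis $(f_p)$ gives
$$
\sum_{m=n}^{N-1}\langle(L_u-n)h_m|h_m\rangle=\sum_{p<N}(\lambda_p-n)\sum_{m=n}^{N-1}a_{pm}\le S .
$$
The operator $D-u-m$ is symmetric and annihilates $\psi_m$. Therefore $\langle(L_u-m)h_m|h_m\rangle=\langle(D-u-m)y_m|y_m\rangle$, and
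\begin{align*}
(m-n)-\langle(L_u-n)h_m|h_m\rangle&=(m-n)\|y_m\|^2+\langle(m-D+u)y_m|y_m\rangle\\
&\le\sum_{k>m}(m-n+k+\max u)|c_k|^2 .
\end{align*}
Summing over $n\le m<N$ and using \eqref{TS}, we obtain the claim.
\end{proof}

By (L2), $\mathcal T_n$ is conserved. This yields the following

\begin{corollary}\label{cor2}
Let $u$ be the solution of \eqref{BO} with $\e=1$ and $u_0\in H^1_{r,0}$, and write $c_k(t):=c_k(u(t))$. Then for any $t\in\R$ and any integer $n\ge0$,
$$
\sum_{k>n}\binom{k-n}{2}|c_k(t)|^2\le\sum_{k>n}(k-n)(2k-n+b)\,|c_k(0)|^2 .
$$
\end{corollary}

\section{Pointwise bounds for the potential}\label{sec3}

Given a smooth $u\in H^0_{r,0}$ and an integer $n\ge0$, set
$$
\alpha_n:=\sum_{k>n}|c_k|,\qquad\rho_n:=\sum_{k>n}(k-n)|c_k|,\qquad\Lambda_n:=n-\lambda_0(u)\ge0 .
$$

\begin{proposition}\label{prop2}
There is an absolute constant $C$ so that on $\T$,
$$
-2\rho_n\ \le\ u+n\ \le\ 4\Lambda_n+C\Big(\rho_n+\alpha_n\rho_n+\sqrt{\alpha_n\rho_n\Lambda_n}\Big).
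$$
\end{proposition}

\begin{remark}
For a potential as in (L3) one has $\rho_N=0$, and hence $0\le u+N\le4(N-\lambda_0)$.
\end{remark}

In this section periodic functions are viewed as functions on $\R$. We write $(f|h):=\frac1{2\pi}\int_\R f\bar h\,dx$ and $\|f\|_\R^2:=(f|f)$. If $f=\int F(\xi)e^{i\xi x}d\xi$, then $\|f\|^2_\R=\int|F|^2d\xi$, and we denote by $f_\pm$ the parts of $f$ with frequencies $\pm\xi>0$. The factor $4$ comes from the following lemma.

\begin{lemma}\label{lem1}
Let $\psi=e^{i\theta}$ be smooth and periodic, with $\theta$ real valued and $\theta(0)=0$. Let $v:=\theta'$ and $\phi(x):=(\psi(x)-1)/x$. Then $\phi\in H^1(\R)$ and
$$
\|\phi\|_\R^2=\Re\,(|D|\psi)(0),\qquad
(v\phi|\phi)=2(D\phi|\phi),\qquad
(|D|\phi|\phi)\ge\tfrac14\|\phi\|_\R^4 .
$$
\end{lemma}

\begin{proof}
The function $\phi$ is smooth, and $\phi$, $\phi'$ are $O(1/|x|)$ at infinity. The first identity follows from
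$$
(|D|\psi)(0)=\frac1\pi\,{\rm p.v.}\!\int_\R\frac{1-\psi(x)}{x^2}\,dx,\qquad 2\,\Re(1-\psi)=|1-\psi|^2 .
$$
Next, $\phi=ie^{i\theta/2}\cdot2\sin(\theta/2)/x$, where the last factor is real. Hence $\Re(\bar\phi D\phi)=\frac12v|\phi|^2$, which gives the second identity. Finally, $|1+x\phi|=1$ means that $\Re(1/\phi(x))=-x/2$ wherever $\phi(x)\neq0$. Consequently, for all $x,x'\in\R$,
$$
|\phi(x)-\phi(x')|\ge\tfrac12|x-x'|\,|\phi(x)|\,|\phi(x')| .
$$
Inserting this into Douglas' formula, we get
$$
(|D|\phi|\phi)=\frac1{4\pi^2}\iint_{\R^2}\frac{|\phi(x)-\phi(x')|^2}{(x-x')^2}\,dx\,dx'\ge\tfrac14\|\phi\|_\R^4 .
$$
\end{proof}

\noindent{\em Proof of Proposition \ref{prop2}.}
We drop the index $n$ from $\alpha_n$, $\rho_n$, $\Lambda_n$ and put $v:=u+n$. These three numbers are invariant under translations of $u$, so any given point of $\T$ may be taken as the origin. Let $\psi:=\psi_n/\psi_n(0)$. Then $D\psi=v\psi$, and Lemma \ref{lem1} applies. Write $\mathcal E:=\|\phi\|_\R^2$. Since $|D|\psi_n=D\psi_n+2|D|y_n$ and $\||D|y_n\|_{L^\infty}\le\rho$, the first identity of the lemma yields
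\begin{equation}\label{vE}
|v(0)-\mathcal E|\le2\rho .
\end{equation}
In particular, $v\ge-2\rho$ everywhere, which is the lower bound.

For the upper bound, choose the origin at a maximum of $v$. By \eqref{vE} and the lower bound, $\|v\|_{L^\infty}\le\mathcal E+2\rho$. If $\mathcal E\le\rho$, we are done. So assume that $\mathcal E>\rho$, whence $\|v\|_{L^\infty}\le3\mathcal E$.

We first estimate $\phi_-$. Since $(e^{ilx}-1)/x=i\int_0^le^{i\xi x}d\xi$, one has $\phi=\int F(\xi)e^{i\xi x}d\xi$, where
$$
|F(-\xi)|\le T(\xi):=\sum_{j>\xi}|c_{n+j}|\qquad\text{for a.e. }\xi>0 .
$$
The function $T$ is nonincreasing, $T\le\alpha$, and $\int_0^\infty T\,d\xi=\rho$. Hence $\xi T(\xi)\le\rho$ and
\begin{equation}\label{phi-}
\|\phi_-\|_\R^2\le\alpha\rho,\qquad(|D|\phi_-|\phi_-)\le\rho^2 .
\end{equation}

To estimate $\phi_+$ we use the Floquet decomposition (cf. \cite[Appendix C]{GK}). For $0<\vartheta<1$, let $\phi_\vartheta:=\sum_{j\ge0}F(\vartheta+j)e^{ijx}\in H_+$. By Parseval's identity,
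$$
((D-v)\phi_+|\phi_+)=\int_0^1\langle(L_u+\vartheta-n)\phi_\vartheta|\phi_\vartheta\rangle\,d\vartheta\ge-\Lambda\|\phi_+\|_\R^2\ge-\Lambda\mathcal E .
$$
Moreover, $|\phi|^2-|\phi_+|^2=\Re\big(\phi_-\overline{(\phi+\phi_+)}\big)$. Together with \eqref{phi-}, this gives
$$
(v\phi|\phi)\le(v\phi_+|\phi_+)+2\|v\|_{L^\infty}\sqrt{\alpha\rho\,\mathcal E}
\le(D\phi_+|\phi_+)+\Lambda\mathcal E+6\sqrt{\alpha\rho}\,\mathcal E^{3/2}.
$$
By Lemma \ref{lem1}, the left hand side equals $2(D\phi_+|\phi_+)-2(|D|\phi_-|\phi_-)$. Using the inequality of that lemma and \eqref{phi-}, we conclude that
$$
\tfrac14\mathcal E^2\le(D\phi_+|\phi_+)+(|D|\phi_-|\phi_-)\le\Lambda\mathcal E+3\rho^2+6\sqrt{\alpha\rho}\,\mathcal E^{3/2}.
$$
Since $\rho<\mathcal E$, it follows that $\mathcal E\le4\Lambda+12\rho+24\sqrt{\alpha\rho}\,\mathcal E^{1/2}$, and therefore
$$
\mathcal E^{1/2}\le(4\Lambda+12\rho)^{1/2}+24\sqrt{\alpha\rho}.
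$$
The upper bound follows by squaring and applying \eqref{vE}. \hfill$\square$

\section{Proof of Theorem \ref{thm1}(i) on the torus}\label{sec4}

If $u$ solves \eqref{BO}, then so does $u(t,x+2mt)-m$ for any $m\in\R$, while
\begin{equation}\label{scale}
U(t,x):=\e^{-1}u(t/\e,x)
\end{equation}
solves \eqref{BO} with $\e=1$. The estimate \eqref{max} is invariant under both transformations. Since the flow is continuous on $H^s_r\subset L^\infty$, we may thus assume that $\e=1$ and that $u_0$ is smooth and of mean zero. Then $a\le0\le b$. Write $\omega:=b-a$. In this section, constants may depend on $s$.

\begin{lemma}\label{lem2}
For any $\mu>0$,
$$
\sum_{\mu\le k+a\le2\mu}|c_k(0)|^2\le CA^2\mu^{-2-2s}.
$$
\end{lemma}

\begin{proof}
The function $G:=\overline{g_\infty}$, formed with $u_0$, satisfies $(D+u_0)G=0$, $|G|=1$, and $|\widehat G(k)|=|c_k(0)|$. Fix $\chi\in C_c^\infty((1/2,4))$ with $\chi=1$ on $[1,2]$, and let $Y:=\chi((D+a)/\mu)$. Then $Y$ is the convolution with a kernel $\kappa$ on $\R$ satisfying $\int|\kappa(x')||x'|^sdx'\le C\mu^{-s}$. One has
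$$
(D+u_0)YG=[u_0,Y]G=\int_\R\kappa(x')\big(u_0-u_0(\cdot-x')\big)G(\cdot-x')\,dx' .
$$
As $\|u_0-u_0(\cdot-x')\|\le CA|x'|^s$, the norm of this function is at most $CA\mu^{-s}$. On the other hand, $u_0\ge a$, and $D+a\ge\mu/2$ on the range of $Y$. Hence
$$
\tfrac\mu2\|YG\|^2\le\langle(D+u_0)YG|YG\rangle\le CA\mu^{-s}\|YG\| ,
$$
which proves the claim.
\end{proof}

\begin{lemma}\label{lem3}
For any $\mu\ge8$ and $t\in\R$,
$$
\sum_{k+a\ge\mu}|c_k(t)|^2\le CA^2(1+\omega/\mu)\,\mu^{-2-2s}.
$$
\end{lemma}

\begin{proof}
Choose an integer $n$ with $\mu/4\le n+a\le\mu/2$. Note that $n>0$. For $k>n$ one has $k-n\le k+a$ and $2k-n+b\le2(k+a)+\omega$. Summing Lemma \ref{lem2} over dyadic blocks, one sees that the right hand side in Corollary \ref{cor2} is at most $CA^2(\mu+\omega)\mu^{-1-2s}$. If $k+a\ge\mu$, then $k-n\ge\mu/2\ge4$, and so $\binom{k-n}2\ge\mu^2/16$. The claim follows.
\end{proof}

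\noindent{\em Proof of Theorem \ref{thm1}(i) for $X=\T$.}
Here $E=1+A^{1/(1+\sigma)}+(A\omega)^{1/(2+\sigma)}$. Choose an integer $n$ so that $\Delta:=n+a$ lies in $[8E,9E]$, and let
$$
\eta:=A\,(1+\omega/\Delta)^{1/2}\Delta^{-1-\sigma}.
$$
By the choice of $\Delta$,
\begin{equation}\label{eta}
\eta\le\eta\,(1+\omega/\Delta)^{1/2}=A\Delta^{-1-\sigma}+A\omega\Delta^{-2-\sigma}\le2 .
\end{equation}
By Lemma \ref{lem3} and the Cauchy-Schwarz inequality, for any $j\ge0$ and $t\in\R$,
$$
\sum_{2^j\Delta\le k+a<2^{j+1}\Delta}|c_k(t)|\le C\eta\,2^{-j(1+\sigma)}.
$$
Since $\sigma>0$, the quantities of Section \ref{sec3}, formed with $u(t)$, satisfy $\alpha_n\le C\eta$ and $\rho_n\le C\eta\Delta$. By (L2) and \eqref{lambda0}, $\Lambda_n\le n+b=\Delta+\omega$. In view of \eqref{eta},
$$
\rho_n+\alpha_n\rho_n+\sqrt{\alpha_n\rho_n\Lambda_n}\le C\Delta .
$$
Proposition \ref{prop2} now gives $-C\Delta\le u(t)+\Delta-a\le4\omega+C\Delta$, which implies \eqref{max}. \hfill$\square$

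\section{Proof of Theorem \ref{thm2} on the torus}\label{sec5}

As in Section \ref{sec4}, we may assume that $u_0$ has mean zero.

\smallskip
\noindent{\em Proof of Theorem \ref{thm2}(i).}
We work with the solution $U$ given by \eqref{scale}, and $c_k$, $\psi_N$, $y_N$ refer to $U$. A function is called {\em negligible} if each of its $C^l$ norms is $O(\e^p)$ for every $p$, uniformly in $t$.

Let us first check that each norm $\|U(t)\|_j$ is bounded by a power of $1/\e$, uniformly in $t$. For $\|U\|_{L^\infty}$, and hence for $j=0$, this follows from Theorem \ref{thm1}(i). Assume that it holds for some $j\ge0$. Iterating the inequalities
$$
\|f\|_{i+1}\le\|L_Uf\|_i+C_i\big(1+\|U\|_{L^\infty}+\|U\|_i\big)\|f\|_i,\qquad0\le i\le j,
$$
one bounds $\|f\|_{j+1}$, for smooth $f\in H_+$, by a power of $1/\e$ times $\sum_{i\le j+1}\|L_U^if\|$. Take $f=\Pi U=-L_U1$. By (L2), the norms $\|L_U^i1\|$ are conserved, and at $t=0$ they are $O(\e^{-i})$. Since $\|U\|_{j+1}\le2\|\Pi U\|_{j+1}$, this completes the induction.

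For $k\ge N$ one has
$$
c_k(0)=\frac1{2\pi}\int_0^{2\pi}e^{ik\varphi}dx,\qquad\varphi:=x+\frac{\partial_x^{-1}u_0}{\e k},\qquad\varphi'\ge\frac\delta{\delta-a},
$$
and all derivatives of $\varphi$ are bounded uniformly in $k$ and $\e$. Repeated integration by parts gives $|c_k(0)|\le C_pk^{-p}$ for any $p$. Now let $k>N$ and apply Corollary \ref{cor2} with $n=k-2$. Since $\max U(0)=b/\e\le CN$, we obtain $|c_k(t)|\le C_pk^{-p}$ for all $p$ and $t$. As $N\ge\delta/\e$, it follows that $y_N$ is negligible. By the preceding paragraph, so is $q:=y_N\overline{\psi_N}$.

For small $\e$, the function $h:=\Pi\psi_N=(1-q)\psi_N$ does not vanish on $\T$ and has winding number $N$. Its holomorphic extension to the unit disc thus has $N$ zeros $z_1,\dots,z_N$. Hence $h=Be^F$, where $B$ is the Blaschke product with these zeros and $F\in H_+$ is smooth. On $\T$, $\Re F=\log|1-q|$ is negligible, and therefore so is $DF=2D\Pi(\Re F)$. Since $DB/B=\sum_jP_{z_j}$,
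$$
U+N=\frac{D\psi_N}{\psi_N}=\sum_{j=1}^NP_{z_j}+DF+\frac{Dq}{1-q}.
$$
This proves the first estimate. Combining it with Theorem \ref{thm1}(i), we get $\sum_jP_{z_j}\le C/\e$. Since $\max P_z\ge1/(1-|z|)$, it follows that $1-|z_j|\ge c\e$. The second estimate is then a consequence of $|\partial_x^lP_z|\le C_l(1-|z|)^{-l}P_z$. \hfill$\square$

\smallskip

For $X=\T$, Theorem \ref{thm2}(ii) follows by applying the next proposition to the solution \eqref{scale}, with $K=K_0/\e$.

\begin{proposition}\label{prop3}
Let $\e=1$, $u_0\in H^0_{r,0}$, $0<r\le1$, and
$$
r^{-1}+r^{-1/2}\|e^{2r|D|}u_0\|\le K<\infty .
$$
Then for any $t\in\R$, $u(t)$ extends holomorphically to $|\Im x|<c/K$ and is bounded there by $CK$. The constants $c,C>0$ are absolute.
\end{proposition}

\begin{proof}
Since $\sum_{k\ne0}e^{-2r|k|}\le1/r$, one has $|u_0|\le K$ on the strip $|\Im x|\le r$. Hence $G=\exp(-i\partial_x^{-1}u_0)$ satisfies $|G|\le e^{rK}$ there. Parseval's identity for $DG=-u_0G$ on the line $\Im x=-r$ gives
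$$
\sum_{k>0}k^2e^{2rk}|c_k(0)|^2\le rK^2e^{2rK}.
$$
As $b\le K$, for any integer $m\ge K$ the right hand side in Corollary \ref{cor2}, with $m$ in place of $n$, is at most $2rK^2e^{-2r(m-K)}$. Let $d:=\lceil2/r\rceil$. Then $\binom d2\ge r^{-2}$ and $d\le3/r\le3K$. Taking $m=m'-d$, we obtain for any integer $m'\ge4K$,
$$
\sum_{k\ge m'}|c_k(t)|^2\le Cr^3K^2e^{-2r(m'-K)},\qquad
\sum_{m'\le k<m'+d}|c_k(t)|\le CrKe^{-r(m'-K)}.
$$
Let $n:=\lceil4K\rceil$. Summing over consecutive blocks of length $d$ yields
\begin{equation}\label{exp}
\sum_{j\ge1}(1+rj)e^{rj/2}|c_{n+j}(t)|\le CrKe^{-3rK}\le C .
\end{equation}
In particular, $\alpha_n\le C$ and $\rho_n\le C/r\le CK$. Furthermore, $\Lambda_n\le n+b\le6K$. By Proposition \ref{prop2}, $v:=u(t)+n$ satisfies $|v|\le CK$ on $\T$.

We now use the variable $z=e^{ix}$. By \eqref{ym} and \eqref{exp}, $y_n$ is holomorphic for $|z|>e^{-r/2}$, and $|\partial_zy_n|\le CK$ there. The function $h:=\Pi\psi_n$ is holomorphic in the unit disc and smooth up to the boundary. On the circle, $|\partial_zh|\le|v|+|\partial_zy_n|\le CK$, and by the maximum modulus principle the same bound holds in the disc. Thus $\psi_n=h+y_n$ extends holomorphically to $e^{-r/2}<|z|<1$, with $|\partial_z\psi_n|\le CK$. Since $|\psi_n|=1$ on the circle and $1/K\le r$, one has $|\psi_n|\ge1/2$ for $e^{-c/K}<|z|\le1$ if $c$ is small enough. Therefore $v=z\partial_z\psi_n/\psi_n$ extends holomorphically to this annulus and is bounded there by $CK$. As $v$ is real on the circle, the Schwarz reflection principle completes the proof.
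\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}(ii) on the line}\label{sec6}

Let $\mathcal D$ be the space of real valued functions on $\R$ whose Fourier transform is in $C_c^\infty(\R\setminus\{0\})$. It is dense with respect to each of the norms $\|f\|_{H^s}$ and $\|e^{2r|D|}f\|_{L^2}$. For $u_0\in\mathcal D$ and $\ell\ge1$, let
$$
u_0^{(\ell)}:=\sum_{j\in\Z}u_0(\cdot+2\pi\ell j).
$$
This function has mean zero. As $\ell\to\infty$, its minimum and maximum tend to $a$ and $b$. By the Poisson summation formula and the convergence of Riemann sums, for any continuous function $M$,
\begin{equation}\label{Riemann}
\|M(D)u_0^{(\ell)}\|_{L^2(-\pi\ell,\pi\ell)}\to\|M(D)u_0\|_{L^2(\R)} .
\end{equation}
Denote by $u^{(\ell)}$ the $2\pi\ell$-periodic solution of \eqref{BO} with datum $u_0^{(\ell)}$. Then
\begin{equation}\label{scale2}
(t,x)\mapsto\ell\,u^{(\ell)}(\ell^2t,\ell x)
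\end{equation}
is a solution on $\T$ with the same $\e$.

\smallskip
\noindent{\em Proof of Theorem \ref{thm1}(i) for $X=\R$.}
The rescaling \eqref{scale2} multiplies $a$ and $b$ by $\ell$, and the norm $A$, taken over one period, by $\ell^{1+\sigma}$. Hence by Section \ref{sec4}, $u^{(\ell)}$ satisfies \eqref{max}, with $a$, $b$, $A$ formed with $u_0^{(\ell)}$ and with the first term of $E$ replaced by $\e/\ell$. By \eqref{Riemann} and Lemma \ref{lem4} below, the claim follows for $u_0\in\mathcal D$. It extends to $H^s_r(\R)$ by the continuity of the flow. \hfill$\square$

\smallskip
\noindent{\em Proof of Theorem \ref{thm2}(ii) for $X=\R$.}
Let $u_0\in\mathcal D$. Apply \eqref{scale2} and then \eqref{scale} to $u^{(\ell)}$. By \eqref{Riemann}, for large $\ell$ the resulting solution satisfies the assumptions of Proposition \ref{prop3}, with $r/\ell$ in place of $r$ and $K=\ell K_0/\e$. Hence $u^{(\ell)}(t)$ is holomorphic and bounded by $CK_0$ for $|\Im x|<c\e/K_0$. By Lemma \ref{lem4} and Montel's theorem, the same holds for $u^\e(t)$. For general $u_0$, use the density of $\mathcal D$, the continuity of the flow in $H^1$, and Montel's theorem once more. \hfill$\square$

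\smallskip
\noindent{\em Proof of Theorem \ref{thm1}(ii).}
Here $a=0$, so item (i) gives $\limsup_{\e\to0}\sup u^\e\le4b$. For the converse we may assume that $b=u_0(x_0)>0$.

We use the soliton resolution theorem of Gassot, G\'erard, and Miller \cite{GGM} in the following form. Let $U$ solve \eqref{BO} on $\R$ with $\e=1$ and a real Schwartz datum $U_0$. The Lax operator $L_{U_0}$ on the Hardy space of the line has essential spectrum $[0,\infty)$ and finitely many negative eigenvalues $\lambda_j$, all simple. There are $x_j\in\R$ and $U_+\in H^1(\R)$ so that in $H^1(\R)$, as $t\to+\infty$,
$$
U(t,x)-\sum_j\frac{4|\lambda_j|}{1+4\lambda_j^2(x-x_j-2|\lambda_j|t)^2}-e^{t\partial_x|D|}U_+\to0 .
$$
The free wave tends to zero in $L^\infty$ by the dispersive estimate and density, and the solitons are positive. Hence $\sup_{t,x}U\ge4|\lambda_j|$ for each $j$.

Take $U_0=u_0/\e$. The function $f:=(\sqrt\e/\pi)^{1/2}(x-x_0+i\sqrt\e)^{-1}$ lies in the Hardy space, and $|f|^2$ is a Poisson kernel concentrating at $x_0$. Therefore
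$$
\e\int_\R(L_{U_0}f)\bar f\,dx=\frac{\sqrt\e}2-\int_\R u_0|f|^2dx\to-b\qquad(\e\to0).
$$
So the lowest eigenvalue satisfies $\e|\lambda_0|\ge b-o(1)$. By \eqref{scale}, $\sup u^\e=\e\sup U\ge4b-o(1)$. \hfill$\square$

\appendix
\section{The limit of large periods}\label{app}

In this appendix $\e>0$ is fixed, and the notation is that of Section \ref{sec6}.

\begin{lemma}\label{lem4}
Let $u_0\in\mathcal D$. Along a sequence $\ell\to\infty$, one has $u^{(\ell)}(t)\to u^\e(t)$ in $L^2_{loc}(\R)$ for any $t\in\R$.
\end{lemma}

\begin{proof}
By the periodic case of Theorem \ref{thm1}(i), rescaled as in Section \ref{sec6}, $u^{(\ell)}$ is bounded in $L^\infty(\R\times\R)$ uniformly in $\ell$. The integrals of $u^2$ and of $\frac\e2u|D|u-\frac13u^3$ over one period are conserved. Together with \eqref{Riemann}, this bounds
$$
\int_{-\pi\ell}^{\pi\ell}|u^{(\ell)}(t,x)|^2dx+\int_{-\pi\ell}^{\pi\ell}\int_\R\frac{|u^{(\ell)}(t,x)-u^{(\ell)}(t,x')|^2}{(x-x')^2}\,dx'dx
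$$
uniformly in $t$ and $\ell$. For test functions $\varphi$ supported in a fixed compact set, $\partial_x|D|\varphi$ decays like $|x|^{-3}$ and $\|\partial_x|D|\varphi\|_{L^1}\le C\|\varphi\|_{H^2}$. Hence by \eqref{BO}, $\partial_tu^{(\ell)}$ is bounded in $L^\infty(\R,H^{-2}_{loc})$. By the theorems of Rellich and Arzel\`a-Ascoli, $u^{(\ell)}$ converges along a sequence to some $w$ in $C([-T,T],L^2_{loc})$ for every $T>0$.

By Fatou's lemma, $w\in L^\infty(\R,H^{1/2}(\R))$. By dominated convergence, $w$ solves \eqref{BO} in the sense of distributions, and $w(0)=u_0$. Molinet and Pilod \cite{MP} proved that such solutions are unique in $L^\infty((0,T),H^s(\R))$ for any $s>1/4$. Since the equation is time reversible, $w=u^\e$.
\end{proof}

\end{document}
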